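# Complete Thermal Ionization in Non-Relativistic QED

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ electrons in a bounded smooth potential, minimally coupled to the quantized electromagnetic field at positive temperature. We prove that in every normal state the expected number of electrons in any bounded region tends to zero in the time mean. Thus an atom or molecule with static nuclei loses all of its electrons. This holds for every temperature and every nonzero charge, without spatial cutoff, dipole approximation, infrared regularization or Fermi Golden Rule condition. The ultraviolet cutoff has to decay more slowly than a Gaussian. The proof combines an entropy estimate for the outgoing radiation with the high-energy asymptotics of four- and five-photon processes.

## 1 Introduction

An atom in black-body radiation should not remain bound. Planck's law gives positive weight to every photon energy, so an electron is eventually knocked out, and the same argument applies to the ion left behind. In the end only the nucleus should remain, however low the temperature. Fröhlich and Merkli draw this picture of *thermal ionization* in the introduction of [10] and leave its complete proof open.

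For confined systems one expects return to equilibrium instead, see [5, 16], and [19] for a discussion of large coupling. Ionization was first proved in [10] for an idealized atom. Fröhlich, Merkli and Sigal [11] treated Schrödinger operators, including regularized Coulomb potentials, with finitely many bound states coupled to the field. Hasler and Siebert [14] treated compactly supported potentials, with a coupling range that is uniform at low temperature; see also [22]. The papers [10, 11, 14] study the kernel of the Liouvillian by positive commutators. They concern one electron coupled linearly to a scalar field. They need a small coupling constant, a Fermi Golden Rule condition, and a spatial cutoff or comparable regularity of the interaction.

For several electrons a spectral statement is not enough, since the absence of stationary states is compatible with one electron leaving and an ion remaining. Without a spatial cutoff, the electrons which have left also keep exchanging radiation with the others, and they may travel along with a light wave.

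Here we prove that all electrons leave, in the minimally coupled model with extended charges [23] and at arbitrary coupling. Four restrictions remain:

- the potential is smooth, so the Coulomb singularity is smeared by the charge distribution;
- Gaussian and compactly supported ultraviolet cutoffs are excluded;
- there is no Zeeman term;
- convergence holds in the time mean, without a rate.

Several ideas are adapted from other contexts. The a priori estimates are a form of passivity [20] and of the entropy balance [17]. That vanishing entropy production forces equilibrium is familiar from Holley's work [15], and our implementation imitates Azuma's inequality [4]. Localizing an interaction by crossing four waves is an idea of Kurylev, Lassas and Uhlmann [18]. The sum rules are of Falk–Bruch type [8]. The last step, a large displacement at bounded energy cost, is in the spirit of Fröhlich and Pfister [12].

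Section 2 contains the model, the theorem and an outline of the proof. Section 3 gives a priori estimates. Sections 4 and 5 establish the KMS condition for time averages, first for the radiation and then for the charges. Section 6 derives local bounds which are uniform in time, and Section 7 proves the theorem. The dynamics is constructed in the appendix.

## 2 Model and the Main Result

### 2.1 The Atom

The electrons have unit mass, positions $x_j\in\mathbb R^3$ and momenta $p_j$, $1\le j\le N$. We assume:

**(H)** The potential $V:\mathbb R^{3N}\to\mathbb R$ is smooth and bounded, together with all its derivatives.

### 2.2 The Quantized Field

Fix $\beta\in(0,\infty)$. Let $\mathfrak h=\{f\in L^2(\mathbb R^3;\mathbb C^3):k\cdot f(k)=0\}$, and put
$$\omega=|k|,\qquad n_\beta=(e^{\beta\omega}-1)^{-1},\qquad \|f\|_\beta^2=\langle f,(1+2n_\beta)f\rangle,\qquad f_t=e^{it\omega}f .$$
We use the Araki–Woods representation [3] on the bosonic Fock space $\mathfrak F$ over $\mathfrak h\oplus\mathfrak h$, with vacuum $\Omega$. For $\|f\|_\beta<\infty$, let $\varphi(f)$ be the Segal field of $\sqrt{1+n_\beta}\,f\oplus\sqrt{n_\beta}\,\bar f$. Then $[\varphi(f),\varphi(g)]=i\operatorname{Im}\langle f,g\rangle$. The operators $W(f)=e^{i\varphi(f)}$ generate a von Neumann algebra $\mathfrak M_{\rm f}$. The free dynamics $\alpha^t(W(f))=W(f_t)$ is generated by $L=d\Gamma(\omega\oplus-\omega)$, and $\Omega$ defines a $\beta$-KMS state.

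For a function of time we write $\hat g(\nu)=\int g(t)e^{i\nu t}dt$ and $g^\beta(t)=g(t+i\beta)$. The same superscript is used for functions of $(x,t)$.

We recall the perturbation theory of KMS states [1, 2], [7, Theorem 5.1]. Let $\mathfrak N=M_d(\mathbb C)\otimes\mathfrak M_{\rm f}$ act in standard form, with vector $\Omega_d=d^{-1/2}\sum_ie_i\otimes e_i\otimes\Omega$. For self-adjoint $Q\in\mathfrak N$ the vector $\Omega_Q=e^{-\beta(L-Q)/2}\Omega_d$ exists. Let $Z(Q)=\|\Omega_Q\|^2$, let $\varrho_Q$ be the normalized vector state, and let $\alpha_Q^t=\operatorname{Ad}e^{it(L-Q)}$. Then:

- **(P1)** $\int g(t)\varrho_Q(y\,\alpha_Q^t(x))\,dt=\int g^\beta(t)\varrho_Q(\alpha_Q^t(x)\,y)\,dt$ for $x,y\in\mathfrak N$ and $\hat g\in C_c^\infty$.
- **(P2)** $\|e^{-\beta(L-Q)/2}X\Omega_d\|=\|X^*\Omega_Q\|\le\|X\|Z(Q)^{1/2}$ for $X\in\mathfrak N$.
- **(P3)** $Z(Q)\le\langle\Omega_d,e^{\beta Q}\Omega_d\rangle$ and $\log Z(Q)-\log Z(Q')\le\beta\varrho_Q(Q-Q')$.

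### 2.3 Liouvillian with Interaction

The charge and the ultraviolet cutoff are contained in a form factor $\kappa$.

**(I)** $\kappa$ is a radial Schwartz function, and $\kappa(k)\ge c\exp(-|k|^{\gamma_0})$ for some $c>0$ and $\gamma_0\in[1,2)$.

With $P_k$ the projection onto $k^\perp$, define for $a=1,2,3$
$$A_a(x)=\varphi(h_{a,x}),\qquad h_{a,x}(k)=\kappa(k)|k|^{-1/2}e^{-ik\cdot x}P_ke_a .$$
All $A_a(x)$ commute with each other. The magnetic and electric fields are $\mathsf B=\operatorname{curl}A$ and $\mathsf E=-i[L,A]$. On $\mathcal H=L^2(\mathbb R^{3N})\otimes\mathfrak F$ let
$$K=\tfrac12\sum_j\pi_j^2+V+L,\qquad \pi_j=p_j-A(x_j),\qquad \mathfrak M=\mathcal L(L^2(\mathbb R^{3N}))\otimes\mathfrak M_{\rm f}.$$
Let $H_0=1+\frac12p^2+x^2+d\Gamma(\langle k\rangle\oplus\langle k\rangle)$, $\|\eta\|_m=\|H_0^{m/2}\eta\|$, and let $\mathcal D$ be the space of smooth vectors of $H_0$.

**Proposition 2.1.** *$K$ is essentially self-adjoint on $\mathcal D$, and $\|e^{-itK}\eta\|_m\le C_me^{C_m|t|}\|\eta\|_m$ for all $m\in\mathbb N$. Moreover $e^{-itK}e^{itL}\in\mathfrak M$.*

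The proof is in the appendix. Consequently $\tau^t(X)=e^{itK}Xe^{-itK}$ is a $W^*$-dynamics on $\mathfrak M$.

### 2.4 Main Result

**Theorem 2.2.** *Assume (H) and (I), and let $\beta>0$. For every normal state $\varrho$ on $\mathfrak M$ and every $r>0$,*
$$\lim_{T\to\infty}\frac1T\int_0^T\varrho\Big(\tau^t\Big(\sum_{j=1}^N\mathbb 1_{|x_j|\le r}\Big)\Big)dt=0 .$$
*In particular, there is no normal $\tau$-invariant state, and the standard Liouvillian of $(\mathfrak M,\tau)$ has no eigenvalues.*

The last assertions follow from the first, because an eigenvector of the standard Liouvillian defines a normal invariant state.

### 2.5 Application

**Corollary 2.3.** *Let $\kappa(k)=\lambda e^{-\langle k/\sigma\rangle}$ with arbitrary $\lambda,\sigma>0$. Let $v_{\rm C}(x)=\int\kappa(k)^2|k|^{-2}e^{ik\cdot x}dk$ be the associated Coulomb potential, and*
$$V=\sum_{i<j}v_{\rm C}(x_i-x_j)-\sum_{j,l}Z_l\,v_{\rm C}(x_j-R_l)$$
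*for finitely many nuclei. At every positive temperature, the probability that at least one electron lies in a given bounded region tends to zero in the time mean.*

Indeed, (H) holds, and (I) holds with $\gamma_0=3/2$. Fermi statistics is covered, since antisymmetric states define normal states on $\mathfrak M$. As (H) requires no decay, the theorem also applies to every realization of a bounded smooth random potential.

### 2.6 Overview of the Proof

Fix a normalized Schwartz function $\phi_0$ and put
$$\xi=\phi_0\otimes\Omega,\quad \xi_t=e^{-itK}\xi,\quad \psi_T(X)=\frac1T\int_0^T\langle\xi_t,X\xi_t\rangle\,dt,\quad \|X\|_T^2=\psi_T(X^*X),\quad\Lambda=\log T .$$
It suffices to prove the theorem for these vectors $\xi$. Indeed, the time averages in the theorem are uniformly bounded positive elements of $\mathfrak M$. If their expectations in $\xi$ tend to zero, they tend to zero on $\mathfrak M'\xi$. These spaces span a dense subspace, so the averages tend to zero strongly.

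Up to time $T$ the electrons explore a phase space volume $T^{O(1)}$. Hence only $O(\Lambda)$ of free energy is available, and velocities and fields are $O(\sqrt\Lambda)$. This amount cannot sustain a non-thermal flux of radiation. So incoming and outgoing fields of frequency $\ll\Lambda$ satisfy the KMS condition in $\psi_T$, up to a negative power of $T$.

There is therefore a window of frequencies between $\sqrt\Lambda$ and $\Lambda^{1/\gamma_0}$ in which photons are both thermal and much harder than any electron momentum. Processes with four or five such photons measure the charge and current densities, which thus satisfy the KMS condition as well. Sum rules then improve the logarithmic bounds to uniform ones.

Finally, in a KMS state a configuration which can be reached at bounded energy cost has probability bounded below. An electron near the origin can be moved to any distant point at bounded cost. This contradicts the finiteness of $N$.

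## 3 A Priori Estimates

All objects may depend on $T$, but constants do not. A quantity is *moderate* if it is $\Lambda^{O(1)}$, and *negligible* if it is $O(\Lambda^{-m})$ for every $m$. We write $\approx$ for equality up to a negligible error.

Let $1\le E\le T$. An *$E$-symbol* is a function on $\mathbb R^{3N}$ with $|\partial^\alpha F|\le C_\alpha E^{|\alpha|}$. An *$E$-field* is an operator $\varphi(g_x)$, $x\in\mathbb R^{3N}$, with $\|\omega^n\partial_x^\alpha g_x\|_\beta\le C_{n\alpha}E^{n+|\alpha|}$. The *generators* are the number $E$, the components of the $\pi_j$, and the $E$-fields. Let $\mathcal P_w(E)$ consist of finite sums of products of $E$-symbols and at most $w$ generators. The commutation relations give
$$[K,\mathcal P_w(E)]\subset E\,\mathcal P_{w+1}(E).\tag{3.1}$$
They also show that every element of $\mathcal P_{w+1}(E)$ is a sum of terms $gZ$, with $g$ a generator and $Z\in\mathcal P_w(E)$.

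A *word* is a product of a fixed number of factors of the following kinds: $e^{-itK}$ with $|t|\le T$; $K$; elements of $\mathcal P_w(E)$; and $W(f)$ with $\varphi(f)$ an $E$-field. A *word vector* is a word applied to $\xi$.

**Lemma 3.1.** *Let $\Theta\ge T$. Suppose that for all $\phi_0$, every word vector with $E=T$ has norm $\Theta^{O(1)}$. Then every word vector $\eta$ and every generator $g$ other than the number $E$ satisfy $\|(p^2+x^2)\eta\|\le\Theta^{O(1)}$ and*
$$\|g\eta\|^2\le C\big(|\langle\eta,K\eta\rangle|+\log\Theta\,\|\eta\|^2+1\big).$$

*Proof.* We have $p=\pi+A$. Factors $x$ can be commuted to $\phi_0$, using $i[K,x]=\pi$ and its integrated form. This gives the first bound.

For every $b$ there is $X\in\mathfrak M$ with $\|X\|\le\Theta^{O(1)}$ and $\|\eta-X\xi\|\le\Theta^{-b}$. This follows by induction on the length of the word. For a factor $e^{-itK}$, use $e^{-itK}X\xi=(e^{-itK}e^{itL})\alpha^{-t}(X)\xi$. Replace an unbounded factor $y$, which is $K$, a component of $p$, or a field, by $i(e^{-i\varepsilon y}-1)/\varepsilon$. On a vector $\eta'$ this costs at most $\varepsilon\|y^2\eta'\|$.

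By the first bound there is a spectral projection $\Pi$ of $p^2+x^2$, of rank $d\le\Theta^{O(1)}$, with $\|\eta-\Pi X\xi\|\le2\Theta^{-b}$. Expanding in a basis of its range gives $(\Pi X\xi)(x)=X(x)\Omega$, with $X(x)\in\mathfrak M_{\rm f}$ and $\int\|X(x)\|^2dx\le d^2\|X\|^2$.

Let $Q(x)=\delta\min\{\varphi(g_x)^2,m\}$. Since $\varphi(g_x)$ is Gaussian in $\Omega$, (P3) gives $Z(Q(x))\le2$ for small $\delta$, uniformly in $m$ and $x$. By (P2) at each $x$,
$$\|e^{-\beta(L-Q)/2}\Pi X\xi\|\le2d\|X\| .$$
Thus the part of $\eta$ on which $L-Q<-C_b\log\Theta$ has norm at most $3\Theta^{-b}$. Also $\|(L-Q)\eta\|\le\Theta^C$, with $C$ independent of $b$ and $m$. Taking $b$ large, we get
$$\langle\eta,(L-Q)\eta\rangle\ge-C\log\Theta\,\|\eta\|^2-1 .$$
Let $m\to\infty$ and insert $L=K-\frac12\sum\pi_j^2-V$. ∎

**Proposition 3.2.** *Let $\sqrt\Lambda\le E\le T$ and $a\ge1$. Let $\eta$ be a word vector with $\|K^l\eta\|\le C_l\,aE^{2l}$ for all $l$. Then*
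$$\|K^lZ\eta\|\le C_l'\,aE^{w+2l}\qquad(Z\in\mathcal P_w(E)).$$
*The same holds with $w=0$ for the factors $Z=e^{-itK}$ and $Z=W(f)$.*

*Proof.* Assume first that Lemma 3.1 applies with $\log\Theta\le E^2$. We prove $\|Z\eta\|\le CaE^w$ by induction on $w$. Let $Z\in\mathcal P_w(E)$. By (3.1), $[K,Z]=E\sum g'Z'$ with $Z'\in\mathcal P_w(E)$. Let $m$ be the maximum of $\|gZ\eta\|$ over a finite set of generators which contains all $g'$. In $\langle Z\eta,[K,Z]\eta\rangle$ we move $g'$ to the left. The induction hypothesis for $\eta$ and $K\eta$ gives
$$m^2\le C\big(a^2E^{2w+2}+m\,aE^{w+1}\big).$$
Hence $m\le CaE^{w+1}$, which closes the induction. Powers of $K$ are commuted to the right by (3.1). For Weyl operators use $W(f)^*KW(f)-K\in\mathcal P_2(E)$.

By Proposition 2.1, Lemma 3.1 applies with $\Theta=e^T$. The argument just given, with $E=T$, shows that all word vectors have norm $T^{O(1)}$. So Lemma 3.1 also applies with $\Theta=T$, and the proposition follows. ∎

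In particular, $\|Z\xi_t\|\le C\Lambda^{w/2}$ for $Z\in\mathcal P_w(1)$ and $|t|\le CT$, and all word vectors with $E=\Lambda$ are moderate. For such words $X$,
$$|\psi_T(\tau^s(X))-\psi_T(X)|\le|s|\Lambda^C/T .\tag{3.2}$$
For times beyond $T$ the bounds grow only logarithmically, so the tails of integrals against Schwartz functions below are harmless.

The classes of symbols and fields are translation invariant. Therefore **all estimates of Sections 3–6 are uniform under a common spatial translation of the test functions.**

## 4 KMS Condition for the Incoming and Outgoing Radiation

### 4.1 Interpolating Fields

Fix exponents $\frac12<b_1<b_2<1/\gamma_0$ and put $R=\lfloor T^{1/20}\rfloor$. We call $f\in\mathfrak h$ *admissible* if it is smooth, supported in $\Lambda^{-C}\le|k|\le C\Lambda^{b_2}$, and each of its derivatives is bounded by $T^{o(1)}$. On such supports, $e^{\beta\omega}$ and $1/\kappa$ have all derivatives bounded by $T^{o(1)}$. This is the only use we make of the size of the lower bound in (I).

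To $f$ we attach the divergence-free solution of the wave equation
$$v_f(x,t)_a=\operatorname{Im}\langle h_{a,x},f_{-t}\rangle .$$
It satisfies $W(f)^*\pi_jW(f)=\pi_j+v_f(x_j,0)$. Put $W_t(f)=\tau^t(W(f_{-t}))$ and $\mathrm j(v)=\sum_jv(x_j)\cdot\pi_j$. Then $\tau^s(W_t(f))=W_{t+s}(f_s)$, and on $\mathcal D$
$$\frac d{dt}W_t(f)=iW_t(f)\,\tau^t\Big(\mathrm j(v_f(\cdot,t))+\tfrac12\sum_jv_f(x_j,t)^2\Big).\tag{4.1}$$
Define $\Phi_t(v_f)=\tau^t(\varphi(f_{-t}))$ and extend $\Phi_t$ complex-linearly. The waves $u=v_f+iv_{f'}$ with admissible $f,f'$ are also called admissible. If $u$ is admissible, so is $u^\beta$.

Kirchhoff's formula gives
$$|v_f(x,t)|\le C_f\langle t\rangle^{-1}\langle|x|-|t|\rangle^{-1},\tag{4.2}$$
where $C_f$ is bounded by finitely many Schwartz seminorms of the Cauchy data. For admissible $f,f'$ we have $C_f\le T^{o(1)}$ and $|\langle f,f'_s\rangle|\le T^{o(1)}\langle s\rangle^{-1}$.

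The supremum of (4.2) is not integrable in time, but averaging repairs this. If $I\subset[-T,T]$ has distance at least $d\ge1$ from $r$, then
$$\int_I\big\|\tau^t\big(\mathrm j(v_f(\cdot,t-r))\big)\big\|_T\,dt\le C\,C_f\sqrt{\Lambda/d}.\tag{4.3}$$
Indeed, the square of the integrand is at most
$$\frac{CC_f^2}{\langle t-r\rangle^{2}}\sum_j\frac1T\int_{-T}^{2T}\big\|\langle|x_j|-|t-r|\rangle^{-1}\pi_j\xi_s\big\|^2ds .$$
Now apply the Cauchy–Schwarz inequality in $t$ and Proposition 3.2.

### 4.2 The Entropy Argument

**Proposition 4.1.** *Let $Y$ be a product of a fixed number of factors $\tau^t(F)$ and $\Phi_t(u')$, where $F$ is a $\Lambda$-symbol, $u'$ is admissible and $|t|\le R$. There is $c>0$ such that for admissible $u$,*
$$\psi_T\big(Y\,\Phi_{\pm R}(u)\big)-\psi_T\big(\Phi_{\pm R}(u^\beta)\,Y\big)=O(T^{-c}).$$

*Proof.* We treat $+R$. The proof for $-R$ is the same with all times reflected.

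*Step 1: Reduction to bounded operators.* By linearity we may assume that $u=v_f$, that the waves in $Y$ are real, and that all one-particle vectors have $\|\cdot\|_\beta\le1$. Choose $\hat g\in C_c^\infty$ equal to one on the frequencies $|\nu|\le C\Lambda^{b_2}$ of $u$, and supported in twice this range. Then $g*u=u$ and $g^\beta*u=u^\beta$, with convolution in time. We can arrange that $\int(|g|+|g^\beta|)\langle s\rangle^2ds\le T^{o(1)}$.

Replace each of the $m$ fields in the expression by a difference quotient of Weyl operators with step $\delta$. By Proposition 3.2 the error is $\delta T^{o(1)}$. Taking $\delta=R^{-1/(4m)}$, we see that it suffices to prove
$$|\psi_T(D)|\le T^{o(1)}R^{-1/2},\qquad D=\int\big(g(s)\,Y\,W_R(f_s)-g^\beta(s)\,W_R(f_s)\,Y\big)ds,\tag{4.4}$$
where $Y$ is now a product of factors $\tau^t(F)$ and $W_t(f')$.

*Step 2: Decoupling of successive time slots.* Let $\ell=R^{10}$ and $t_*=(R+1)\ell$. For $1\le n\le R$ put $Y_n=\tau^{n\ell}(Y)$ and $t_n=n\ell+R$. We modify $Y_n$ so that it almost commutes, in norm, with the radiation emitted in earlier slots.

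Let $c(r)=\Lambda c_0(\Lambda r)$, where $c_0\in C_c^\infty(-1,1)$ is even, nonnegative and has integral one. Then $\tilde f=f/\hat c(\omega)$ is admissible, and $f_s=\int c(r-s)\tilde f_r\,dr$. Let $B_1,B_2,\dots$ be independent Brownian motions on $[-R-1,R+1]$, started at the left endpoint, and set
$$G_n=R\sum_{m<n}\int B_m(r)\tilde f_{m\ell+r}\,dr,\qquad Y_n'=\mathbb E\,W_{t_*}(G_n)^*\,Y_n\,W_{t_*}(G_n).$$
For $m<n$ and $|s|\le R$, adding $f_{m\ell+s}$ to $G_n$ shifts $B_m$ by $c(\cdot-s)/R$. By the Cameron–Martin formula this changes the law by at most $\|c'\|_2/R$ in total variation. Hence
$$\|[Y_n',W_{t_*}(f_{m\ell+s})]\|\le T^{o(1)}/R\qquad(m<n,\ |s|\le R).\tag{4.5}$$

Define $D_n$ as in (4.4), with $Y_n'$ in place of $Y$ and $W_{t_*}(f_{n\ell+s})$ in place of $W_R(f_s)$. We claim that
$$|\psi_T(D_n)-\psi_T(D)|\le T^{o(1)}R^{-1/2}.\tag{4.6}$$
We may restrict the integrals to $|s|\le R/2$. The total weight $|G|=R\sum_m\int|B_m|$ satisfies $\mathbb E|G|^2\le CR^8$. In the expression
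$$\psi_T\big(W_{t_*}(G_n)^*\,Y_n\,W_{t_*}(G_n)W_{t_*}(f_{n\ell+s})\big)$$
the last two factors form one Weyl operator, up to a constant phase. So there is one Weyl operator at each end, acting directly on $\xi_t$. By (4.1)–(4.3), replacing $t_*$ by $t_n$ in both costs at most
$$T^{o(1)}\big(|G|\ell^{-1/2}+|G|^2\ell^{-1}+R^{-1/2}\big).$$

Next we commute $W_{t_n}(G_n)$ through $Y_n$, factor by factor. For $|t-n\ell|\le R$, the wave of $G_n$ is bounded by $T^{o(1)}|G|/\ell$. By (4.1) and Proposition 3.2, changing the time of $W_t(G_n)$ within this window costs $T^{o(1)}R(|G|/\ell+|G|^2/\ell^2)$ on the word vector to its right. At equal times, $W_t(G_n)$ commutes with $\tau^t(F)$. It commutes with $W_t(f'_{n\ell})$ up to a phase of size $T^{o(1)}|G|/\ell$.

The order $WY$ is treated by taking adjoints. We arrive at $\psi_T(\tau^{n\ell}(D))$, and (3.2) gives (4.6).

*Step 3: Entropy.* Fix $t\in[0,T]$ and write $\xi_{t+t_*}=U\xi$ with a unitary $U\in\mathfrak M$. By Lemma 3.1 there is a spectral projection $\Pi$ of $p^2+x^2$, of rank $d\le T^C$, such that $\eta=\Pi\xi_{t+t_*}$ is within $1/T$ of $\xi_{t+t_*}$. In the standard representation of $\mathfrak N=\Pi\mathfrak M\Pi$ we have $\eta\otimes e_1=X\Omega_d$, where $X=\sqrt d\,\Pi U|\phi_0\rangle\langle e_1|$. Also $\|L\eta\|\le C\Lambda$. So (P2) and Jensen's inequality give, for self-adjoint $Q\in\mathfrak N$,
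$$\langle\eta,Q\eta\rangle\le C\Lambda+\beta^{-1}\max\{\log Z(Q),0\}.\tag{4.7}$$

Put $y_n=\Pi\tau^{-t_*}(Y_n')\Pi$ and $w_n=W(f_{n\ell-t_*})$. Then
$$d_n:=\Pi\tau^{-t_*}(D_n)\Pi=\int\big(g(s)\,y_n\alpha^s(w_n)-g^\beta(s)\,\alpha^s(w_n)y_n\big)ds .$$
For $|z|=1$ and $\varepsilon=R^{-1/2}$, let $Q_n=\varepsilon\sum_{m\ge n}\operatorname{Re}(zd_m)$.

By (4.5) and the decay of $\langle f,f_s\rangle$, the terms with $m>n$ commute with $\alpha^r(w_n)$ up to $T^{o(1)}/R$ when $|r|\le R$. For $|r|>R$ we use the trivial bound. In both cases
$$\|[Q_n,\alpha^r(w_n)]\|\le\varepsilon T^{o(1)}\langle r\rangle .$$
Duhamel's formula yields $\|\alpha^s_{Q_n}(w_n)-\alpha^s(w_n)\|\le\varepsilon T^{o(1)}\langle s\rangle^2$. Therefore $|\varrho_{Q_n}(d_n)|\le\varepsilon T^{o(1)}$ by (P1). Summing (P3) over $n$, we obtain $\log Z(Q_1)\le R\varepsilon^2T^{o(1)}$.

Insert $Q_1$ in (4.7) and divide by $\varepsilon R$. This gives
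$$\operatorname{Re}\,\frac zR\sum_n\langle\eta,d_n\eta\rangle\le T^{o(1)}R^{-1/2}.$$
Averaging over $t$ and using (4.6) proves (4.4). ∎

## 5 KMS Condition for the Charges

For Schwartz functions $G$ on $\mathbb R^4$, scalar and vector-valued respectively, put
$$\mathrm n(F)=\sum_jF(x_j),\qquad\rho(G)=\int\tau^t\big(\mathrm n(G(\cdot,t))\big)dt,\qquad \mathrm J(G)=\int\tau^t\big(\mathrm j(G(\cdot,t))\big)dt .$$
Let $\mathcal G$ be the class of $G$ whose Fourier transform is supported in a ball of radius $C\Lambda^{b_1}$, and for which every Schwartz seminorm of $G$ and of $G^\beta$ is moderate. A *test operator* is either a product of factors $\tau^t(F)$, with $1$-symbols $F$ and $|t|\le R$, or a $1$-field $\varphi(f)$ with $f$ admissible.

**Proposition 5.1.** *For $G\in\mathcal G$ and every test operator $Y$,*
$$\psi_T(Y\rho(G))\approx\psi_T(\rho(G^\beta)Y),\qquad \psi_T(Y\mathrm J(G))\approx\psi_T(\mathrm J(G^\beta)Y).$$

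### 5.1 The Probes

We use $n=4$ or $n=5$ waves. Let $e=e_3$; the other directions are obtained by rotation. Put
$$m_1=(3,4,0),\qquad m_2=(3,-4,0),\qquad m_3=(-8,0,0).$$
Let $m_4=(2,0,0)$ if $n=4$, and $m_4=m_5=(1,0,0)$ if $n=5$. Let $\epsilon_1=\epsilon_2=1$, and $\epsilon_i=-1$ otherwise. Then $\sum m_i=0$ and $\sum\epsilon_i|m_i|=0$, but no nonempty proper subset of the $m_i$ has sum zero.

The velocities $c_i=\epsilon_im_i/|m_i|$ satisfy $c_1\ne c_2$. By the implicit function theorem, the $m_i$ therefore extend to smooth functions of $\zeta'\in\mathbb R^4$ near zero with $\sum(m_i,\epsilon_i|m_i|)=\zeta'$.

Let $s$ be of order $\Lambda^{-b_2}$, let $\zeta=(q,\nu)$ satisfy $|\zeta|\le C\Lambda^{b_1}$, and put $z=(s,s\zeta)$. From now on $m_i=m_i(s\zeta)$. Fix $b(x)=\int\hat b(r)e^{ir\cdot x}dr$ with $\hat b\in C_c^\infty$ and $b(0)\ne0$. Define
$$u_i=e^{i(m_i\cdot x-\epsilon_i|m_i|t)/s}\,a_i,\qquad a_i(x,t)=\int\hat b(r)\,P_{m_i+sr}e\;e^{ir\cdot x-i\epsilon_it(|m_i+sr|-|m_i|)/s}dr .$$
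The $u_i$ are admissible waves. The envelopes $a_i$ are smooth in $z$ near zero, and $a_i=e\,b(x-c_it)$ at $z=0$. They have two properties, which $a_i^\beta$ shares.

**(E1)** Each $(x,t)$-derivative of $a_i$ is bounded uniformly, and also by $C\Lambda^{C_0}\langle t\rangle^{-1}$, where $C_0$ does not depend on the order of the derivative. The second bound is (4.2), applied to the wave obtained by restoring the phase factor.

**(E2)** A product of $(x,t,z)$-derivatives of $a_1,\dots,a_n$, all taken at the same $x$, decays faster than any power of $t$, uniformly in $x$ and $z$. Indeed, $|x-c_it|\ge|c_1-c_2||t|/2$ for $i=1$ or $i=2$, and then the phase in $a_i$ is non-stationary.

By (4.1), $W_t(f)^*W_{-R}(f)$ solves a Schrödinger equation with the external vector potential $v_f$. For $I\subset\{1,\dots,n\}$, let $S_I(t)$ be its mixed derivative at $f=0$ in the directions $u_i$, $i\in I$, extended complex-multilinearly. Then $S_\emptyset=1$, $S_I(-R)=0$ for $I\ne\emptyset$, and
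$$\dot S_I=-i\sum_{I'\subset I,\ |I'|=1,2}\tau^t(U_{I'})\,S_{I\setminus I'},\qquad U_{\{i\}}=\mathrm j(u_i),\quad U_{\{i,i'\}}=\mathrm n(u_i\cdot u_{i'}).\tag{5.1}$$

The operator $S=S_{\{1,\dots,n\}}(R)$ is a linear combination of products of the $n$ fields $\Phi_{\pm R}(u_i)$. Applying Proposition 4.1 $n$ times, we find
$$\psi_T(YS)-\psi_T(S^\beta Y)=O(T^{-c}),\tag{5.2}$$
where $S^\beta$ is built from the $u_i^\beta$. Thus $S^\beta$ is $e^{\beta\nu}$ times the amplitude with envelopes $a_i^\beta$.

### 5.2 High-Energy Expansion

Let $a_0(x,t)=\prod_ib(x-c_it)$, with the velocities taken at $z=0$. It is a nonzero Schwartz function on $\mathbb R^4$ with compactly supported Fourier transform. Put $G_\zeta=a_0\,e^{i(q\cdot x-\nu t)}$.

**Lemma 5.2.** *There are operators $X_l$, independent of $s$, with the following property. For every $M$, and for $\eta=\xi_t$ or $\eta=Y\xi_t$ with $0\le t\le T$,*
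$$\Big\|\Big(is^{2-n}S-\sum_{l<M}s^lX_l\Big)\eta\Big\|\le C_M\Lambda^C(s\Lambda^{b_1})^M,$$
*where $C$ does not depend on $M$. Moreover, with constants $c\neq0$:*

- *if $n=4$, then $X_0=c\,\rho(G_\zeta)$;*
- *if $n=5$, then $X_1=c\,\mathrm J(eG_\zeta)+\rho(\tilde a\,e^{i(q\cdot x-\nu t)})$.*

*Here $\tilde a$ is a combination, with coefficients $O(1+|\zeta|)$, of fixed Schwartz functions with compactly supported Fourier transform. The same holds for $e^{-\beta\nu}S^\beta$, with $a_0^\beta,\tilde a^\beta$ in place of $a_0,\tilde a$.*

*Proof.* *Step 1: An approximate solution of (5.1).* A map $\sigma:I\to\{1,\dots,N\}$ assigns waves to electrons. Let $m_\sigma\in\mathbb R^{3N}$ have $j$-th component $\sum_{\sigma(i)=j}m_i$, and put
$$\nu_\sigma=\sum_{i\in I}\epsilon_i|m_i|,\qquad\theta_\sigma=(m_\sigma\cdot x-\nu_\sigma t)/s .$$
For $I\neq\emptyset$, $|m_\sigma|$ is bounded below unless $I$ is the full set and $\sigma$ is constant. We call these exceptional maps *resonant*.

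With $\mathrm D=\partial_t+i[K,\cdot]$ and $\sigma$ non-resonant, we have
$$\mathrm D(e^{i\theta_\sigma}P)=e^{i\theta_\sigma}\frac{i|m_\sigma|^2}{2s^2}(1+\mathcal N_\sigma)P,\qquad \mathcal N_\sigma=\frac2{|m_\sigma|^2}\big(s\,m_\sigma\cdot\pi-s\nu_\sigma-is^2\mathrm D\big).$$
By (3.1), $\mathcal N_\sigma$ maps $\mathcal Q_m:=\sum_{w\ge m}s^w\mathcal P_w(1)$ into $\mathcal Q_{m+1}$. Starting from $P_\emptyset=1$, define
$$F_\sigma=\sum_{i\in I}a_i(x_{\sigma(i)},t)\cdot\big(s\pi+m_{\sigma\setminus i}\big)_{\sigma(i)}P_{\sigma\setminus i}+\sum_{\substack{i<i'\\ \sigma(i)=\sigma(i')}}(a_i\cdot a_{i'})(x_{\sigma(i)},t)\,P_{\sigma\setminus\{i,i'\}},$$
$$P_\sigma=-\frac2{|m_\sigma|^2}\sum_{l<M}(-\mathcal N_\sigma)^lF_\sigma .$$
Here $\sigma\setminus i$ is the restriction of $\sigma$ to $I\setminus\{i\}$. Put $\Gamma_I=s^{|I|}\sum_\sigma e^{i\theta_\sigma}P_\sigma$, summed over non-resonant $\sigma$.

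Then $\tau^t(\Gamma_I)$ solves (5.1), apart from two kinds of terms. There are remainders in $s^{|I|-2}e^{i\theta_\sigma}\mathcal Q_M$. For the full set there is also the resonant source $-is^{n-2}\sum_\sigma e^{i\theta_\sigma}F_\sigma$.

*Step 2: The errors.* Subtract the approximate solution from $S_I$ and iterate (5.1). The error becomes a sum of at most $n$-fold time integrals. Each integrand is a product of evolved vertices $U_{I'}$, applied to one evolved remainder, or to a boundary value of some $\Gamma_I$ at $t=\pm R$.

Every term contains an envelope. By (E1), boundary values carry a factor $\Lambda^{C_0}/R$, while vertices and remainders carry a factor $\Lambda^{C_0}\langle t\rangle^{-1}$. The integral of the latter over $[-R,R]$ is at most $C\Lambda^{C_0+1}$.

Apply Proposition 3.2 first with $E=\sqrt\Lambda$, to $Y$ and the element of $\mathcal Q_M$. Then apply it with $E=\Lambda$, to the phase and the at most $n-1$ vertices. The total error is at most $C_M\Lambda^C(s\sqrt\Lambda)^M$, with $C$ independent of $M$. Up to this error,
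$$is^{2-n}S\eta=\sum_j\int\tau^t\big(e^{i(q\cdot x_j-\nu t)}F_{\sigma\equiv j}(t)\big)\eta\,dt ,\tag{5.3}$$
where (E2) allowed us to extend the integral to $\mathbb R$.

*Step 3: Taylor expansion.* The operator $F_{\sigma\equiv j}$ is a finite sum of terms $s^wZ_w$ with $Z_w\in\mathcal P_w(1)$. Their coefficients are smooth in $z$ and contain all $n$ envelopes at $x_j$. Expand them in $z=(s,s\zeta)$. By (E2) and Proposition 3.2, the terms of order at least $M$ in $s$ contribute $O((s\Lambda^{b_1})^M\Lambda^C)$ to (5.3). The lower orders define the $X_l$.

At $z=0$ we have $a_i\cdot m_{i'}=0$. So each single-photon vertex in $F_\sigma$ raises the order by at least one, as does each $\mathcal N_\sigma$. For $n=4$, the term of order zero consists of two pair vertices and equals
$$-2a_0\sum_{i<i'}|m_i+m_{i'}|^{-2}.$$

For $n=5$ there is no term of order zero. At order one there are two pair vertices and one single vertex. The single vertex contributes either $e\cdot\pi_j$ or the linear Taylor term of $a_i\cdot m_{\sigma\setminus i}$. Moving $\pi_j$ to the right, we obtain $c\,a_0\,e\cdot\pi_j+\tilde a$, with $\tilde a$ as stated and
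$$c=\sum4\,\Big|\sum_{i\in I_1}m_i\Big|^{-2}\Big|\sum_{i\in I_1\cup I_2}m_i\Big|^{-2}>0 .$$
The sum runs over the ordered partitions $(I_1,I_2,I_3)$ into two pairs and a singleton.

The whole construction commutes with the replacement of $t$ by $t+i\beta$ in the envelopes. ∎

*Proof of Proposition 5.1.* Use Lemma 5.2 for $s=l\Lambda^{-b_2}$, $l=1,\dots,M$, and invert the Vandermonde matrix. This expresses $X_0$ and $X_1$ as moderate combinations of amplitudes $S$, up to an arbitrary negative power of $\Lambda$. For $n=4$, (5.2) then shows that
$$(1+e^{\beta\nu})^{-1}\big|\psi_T(Y\rho(G_\zeta))-\psi_T(\rho(G_\zeta^\beta)Y)\big|\tag{5.4}$$
is negligible. The same proof applies to the translates $G_{\zeta,y}$, in which $a_0$ is shifted by a moderate $y\in\mathbb R^4$.

Every $G\in\mathcal G$ has the windowed Fourier expansion $G=\iint c(\zeta,y)G_{\zeta,y}\,d\zeta\,dy$, where $c(\zeta,y)$ is a constant multiple of $\langle G_{\zeta,y},G\rangle$. This coefficient vanishes unless $|\zeta|\le C\Lambda^{b_1}$. Shifting the $t$-contour by $i\beta$ gives
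$$(1+e^{\beta\nu})|c(\zeta,y)|\le\Lambda^C\langle y\rangle^{-6}.$$
Integrate (5.4), and use trivial bounds where $|y|$ exceeds a large power of $\Lambda$. This proves the assertion for $\rho$.

The function $(1+e^{\beta\nu})^{-1}\tilde ae^{i(q\cdot x-\nu t)}$ belongs to $\mathcal G$, so the density term in $X_1$ is now under control. The case $n=5$ therefore gives (5.4) for $\mathrm J(eG_\zeta)$, and we conclude in the same way. ∎

### 5.3 Sharp-Time Densities and Fields

Let $\mathcal F$ be the space of $f\in\mathfrak h$ which are smooth away from zero and satisfy $|\partial^\alpha f|\le C_{\alpha n}|k|^{-1/2-|\alpha|}\langle k\rangle^{-n}$ for all $\alpha,n$. It contains the $h_{a,x}$.

**Corollary 5.3.** *Let $X=\mathrm n(F)$ with $F$ a real Schwartz function, or $X=\varphi(f)$ with $f\in\mathcal F$. Suppose that $\hat g$ is supported in $|\nu|\le C\Lambda^{b_1}$, and that $g,g^\beta$ have moderate Schwartz seminorms. Then*
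$$\int g(t)\,\psi_T(X\tau^t(X))\,dt\approx\int g^\beta(t)\,\psi_T(\tau^t(X)X)\,dt .$$

*Proof.* For $X=\mathrm n(F)$, remove the spatial frequencies above $\Lambda^{b_1}$, which is negligible. Then apply Proposition 5.1 to $F(x)g(t)$.

For $X=\varphi(f)$, cut $f$ off smoothly to $\Lambda^{-C}\le|k|\le\sqrt\Lambda$. By Proposition 3.2, the error is an arbitrary negative power of $\Lambda$ if $C$ is large. Now $v=v_f$ has moderate Cauchy data. By (4.1),
$$\tau^t(X)=\Phi_{-R}(v(\cdot,\cdot-t))+\int_{-R}^t\tau^r\big(\mathrm j(v(\cdot,r-t))\big)dr .\tag{5.5}$$
By (4.3), we may drop the range $r<t-R_1$, where $R_1$ is a large power of $\Lambda$. Integration against $g$ then gives $\Phi_{-R}(g*v)+\mathrm J(G)$, where
$$G(x,r)=\int_{-R_1}^0g(r-r')v(x,r')\,dr'$$
belongs to $\mathcal G$. Integration against $g^\beta$ gives $\Phi_{-R}((g*v)^\beta)+\mathrm J(G^\beta)$. Apply Propositions 4.1 and 5.1. ∎

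## 6 Uniform Local Bounds

### 6.1 Sum Rules

We write $\dot X=i[K,X]$.

**Lemma 6.1.** *Let $X$ be as in Corollary 5.3, and let $\lambda\ge4/\beta$ be fixed. Then*
$$\Big\|\int e^{-|t|}\tau^t(\dot X)\,dt\Big\|_T^2\le C\,\psi_T([X,[K,X]])+o(1),\tag{6.1}$$
$$\|\dot X\|_T^2\le\frac\lambda2\psi_T([X,[K,X]])+\frac1{2\lambda}\psi_T([\dot X,[K,\dot X]])+o(1).\tag{6.2}$$
*The errors are uniform for bounded sets of $F$ or $f$ and their translates.*

*Proof.* Let $c(t)=\psi_T(X\tau^t(X))$. Let $\theta\in C_c^\infty(\mathbb R)$ be real, even and equal to one near zero. For a smooth function $P(\nu)$ with polynomially bounded derivatives, put
$$\langle P\rangle=\int g(t)c(t)\,dt,\qquad\hat g(\nu)=P(\nu)\,\theta(\Lambda^{-b_1}\nu)^2 .$$
We use three facts.

(i) By Proposition 3.2, each time derivative of $\tau^t(X)$ costs $\sqrt\Lambda\ll\Lambda^{b_1}$. So the cutoff $\theta$ has a negligible effect on $X$. For polynomials, $\langle P\rangle\approx\psi_T(X\,P(\operatorname{ad}K)X)$.

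(ii) For real $P$, (3.2) gives $\langle P^2\rangle\approx\|\int g_1(t)\tau^t(X)dt\|_T^2\ge0$, where $\hat g_1=P\,\theta(\Lambda^{-b_1}\cdot)$.

(iii) Let $P$ be an odd polynomial. The function $g$ belonging to $P/(1+e^{\beta\nu})$ satisfies $g^\beta(t)=-g(-t)$. Corollary 5.3 and (3.2) give $\langle P/(1+e^{\beta\nu})\rangle\approx0$. Hence $\langle P\rangle\approx\langle P\tanh(\beta\nu/2)\rangle$.

The functions
$$C\nu\tanh\frac{\beta\nu}2-\frac{4\nu^2}{(1+\nu^2)^2}\qquad\text{and}\qquad\Big(\lambda\nu+\frac{\nu^3}\lambda\Big)\tanh\frac{\beta\nu}2-\nu^2$$
are squares of real smooth functions with polynomially bounded derivatives. For the first, take $C$ large. For the second, use $\tanh y\ge y/(1+y)$ for $y\geq 0$. By (i) and (3.2), $2\langle\nu\rangle$ and $2\langle\nu^3\rangle$ are the two double commutators, up to negligible errors. The lemma follows from (ii) and (iii). ∎

### 6.2 Fields and Kinetic Energy

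Let $w(x)=e^{-\langle x\rangle}$. For $D\ge1$ define
$$\mu_D=\sup_y\sum_j\big\|w\big(\tfrac{x_j-y}D\big)\pi_j\big\|_T^2,\qquad\mu_{\rm f}=\sup_y\sum_{|\alpha|\le4}\big(\|\partial^\alpha\mathsf B(y)\|_T^2+\|\partial^\alpha\mathsf E(y)\|_T^2\big).$$
So far we only know that these are $O(\Lambda)$.

**Proposition 6.2.** *As $T\to\infty$, $\mu_{\rm f}$ stays bounded and $\limsup\mu_D\le CD^{3/2}$. Moreover, if $g/\omega\in\mathcal F$ and $a\in\mathbb R^3$, then*
$$\limsup_T\,\sup_x\|\varphi(e^{-ik\cdot x}g)\|_T\le C\|\langle k\rangle^3|k|^{-3/2}g\|,\tag{6.3}$$
$$\limsup_T\,\sup_x\|A(x)-A(x+a)\|_T\le C .\tag{6.4}$$
*The constant $C$ does not depend on $D$, $g$ or $a$.*

*Proof.* *Step 1: Fields in terms of currents.* Summing over unit cubes and using Sobolev's inequality gives $\|\mathrm j(v)\|_T^2\le C\mu_1\|v\|_{H^2}^2$.

Put $g'=(1+\omega^2)g$, $f=g'/(i\omega)$ and $X=\varphi(f)$. Then
$$\dot X=\varphi(g')+\mathrm j(v_f(\cdot,0)),\qquad[X,[K,X]]=\langle f,\omega f\rangle+\sum_jv_f(x_j,0)^2\le C\|\omega^{-1/2}g'\|^2 .$$
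As in (5.5), $\tau^t(\varphi(g'))-\varphi(g'_t)$ is an integral of currents over $[0,t]$. Their test functions have $H^2$-norm at most $C\|\omega^{-1/2}g\|$. Since $\frac12\int e^{-|t|}g_t'\,dt=g$, (6.1) yields
$$\|\varphi(g)\|_T\le C(1+\sqrt{\mu_1})\,\|\omega^{-1/2}g'\|+C\|\mathrm j(v_f(\cdot,0))\|_T+o(1).\tag{6.5}$$
We have $\|v_f(\cdot,0)\|_{H^2}\le C\||k|^{-3/2}g\|$, which is finite for $\mathsf B$, $\mathsf E$ and their derivatives. Hence
$$\mu_{\rm f}\le C(1+\mu_1).\tag{6.6}$$

*Step 2: Collective currents.* Fix $D$ and $y$. Write $\mu=\mu_D$, $w_j=w((x_j-y)/D)$ and $\mathcal B=(1+\mu_{\rm f})D^3$. By Sobolev's inequality, $\|w_j\partial^\alpha\mathsf B(x_j)\|_T^2\le C\mathcal B$ for $|\alpha|\le2$, and likewise for $\mathsf E$.

Let $Q\ge\ell\ge1$ be fixed, and let $Q\le|q|\le Qe^\ell$. Apply (6.2) to $X=\mathrm n(F)$, where $F$ is the real or the imaginary part of $|q|^{-1}w((x-y)/D)\,e^{iq\cdot(x-y)}$. The first double commutator is $\sum_j|\nabla F(x_j)|^2\le C$.

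For the second, each derivative of $\nabla F$ costs at most $C_\ell Q$. Up to reordering, it is a sum of terms with coefficients bounded by $C_\ell w_j^2$ and of the types
$$Q^2\pi\pi,\quad Q^3\pi,\quad Q^4,\quad Q\pi\mathsf B,\quad\pi\,\partial\mathsf B,\quad\mathsf B\mathsf B,\quad Q^2\mathsf B,\quad Q\,\partial\mathsf B,\quad\partial^2\mathsf B,\quad Q\mathsf E,\quad\partial\mathsf E ,$$
all at the same electron $j$, plus terms bounded by $C_\ell Q$. So its expectation is at most $C_\ell(Q^2\mu+Q^4+\mathcal B)$.

Add the two inequalities. Average over the direction $\hat q$ of $q$, and uniformly over $\log|q|$. With $\mathcal K(z)$ the average of the matrix $\hat q\otimes\hat q\,\cos(q\cdot z)$, we obtain
$$\sum_{i,j}\psi_T\big(\pi_i\cdot w_iw_j\mathcal K(x_i-x_j)\pi_j\big)\le\frac{C\mu}{Q^2}+C_\ell\Big(Q^2+\lambda+\frac{Q^2\mu+Q^4+\mathcal B}\lambda\Big)+o(1).\tag{6.7}$$

Fix $\chi\in C_c^\infty(\{|x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball. Put $\vartheta(z)=\ell^{-1}\int_0^\ell\chi(Qe^rz)\,dr$. The spherical average of $\hat q\otimes\hat q\cos(\hat q\cdot z)$ differs from $\chi(z)/3$ times the identity by $O(\min\{|z|,|z|^{-1}\})$. Therefore $\mathcal K=\vartheta/3+O(1/\ell)$ uniformly.

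*Step 3: Relative velocities.* Let $z=x_i-x_j$ and $w_{ij}=w_iw_j\vartheta(z)$. On the support of $w_{ij}$ we have $|z|\le2/Q$, and $|z||\nabla w_{ij}|\le Cw_iw_j/\ell$. Apply $\psi_T(\dot Z)=o(1)$ to $Z=w_{ij}\,z\cdot(\pi_i-\pi_j)$. This gives
$$\psi_T\big((\pi_i-\pi_j)\cdot w_{ij}(\pi_i-\pi_j)\big)\le\frac{C\mu}\ell+C_\ell\Big(Q\sqrt\mu+Q^2+\sqrt{\mathcal B}+\frac{\sqrt{\mu\mathcal B}}Q\Big)+o(1).\tag{6.8}$$
The first term on the right comes from $\nabla w_{ij}$. The others come from reordering and from the forces, which carry the factor $|z|$.

Since $\vartheta\ge0$ and $\vartheta(0)=1$,
$$\sum_j\pi_j\cdot w_j^2\pi_j\le\sum_{i,j}\pi_i\cdot w_{ij}\pi_j+\frac12\sum_{i,j}(\pi_i-\pi_j)\cdot w_{ij}(\pi_i-\pi_j).$$
Insert (6.7) and (6.8), and take the supremum over $y$. Choose first $\ell$ large, and then $\lambda$ a large multiple of $Q^2$. The terms containing $\mu$ can be absorbed on the left, and we are left with
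$$\mu_D\le C\big(Q^2+Q^{-2}(1+\mu_{\rm f})D^3\big)+o(1)\qquad(Q\ge\ell).$$
For $D=1$ and large $Q$, this and (6.6) show that $\mu_1$ and $\mu_{\rm f}$ are bounded. The choice $Q=\ell D^{3/4}$ then gives the bound on $\mu_D$, and (6.5) gives (6.3).

*Step 4: Proof of (6.4).* Use (6.5) with $g=h_{c,x}-h_{c,x+a}$, $c=1,2,3$. The norm $\|\omega^{-1/2}g'\|$ is bounded uniformly in $a$. The function $v_f(\cdot,0)$ is a difference of two translates of a fixed function $v_0$, whose Fourier transform has a singularity of order $|k|^{-2}$ at zero. Thus $|v_0|\le C\langle\cdot\rangle^{-1}$ and $|\nabla v_0|\le C\langle\cdot\rangle^{-2}$.

For fixed $a$ the difference decays quadratically. So the region at distance more than $D_0$ from both centres contributes arbitrarily little when $D_0$ is large, by the bound on $\mu_1$. The remaining region contributes at most
$$C\sum_{D\text{ dyadic}}D^{-1}\limsup\mu_D^{1/2}\le C\sum_{D\text{ dyadic}}D^{-1/4}\leq C .\qquad∎$$

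## 7 Proof of the Main Theorem

### 7.1 The Limit State

Let $\psi$ be a weak-$*$ cluster point of $\psi_T$ on $\mathfrak M$ as $T\to\infty$, and put $\|X\|_\psi^2=\psi(X^*X)$. The state $\psi$ is $\tau$-invariant.

Let $\mathfrak B$ be the unital $C^*$-algebra generated by the $\rho(G)$, with $G$ a fixed Schwartz function having compactly supported Fourier transform. Let $\mathfrak A$ be generated by $\mathfrak B$ and the operators $\tau^t(\mathrm n(F))$, $F\in C_c^\infty(\mathbb R^3)$.

**Lemma 7.1.** *For $X\in\mathfrak A$ and $t_0>0$,*
$$\psi(XX^*)\ge e^{-2\beta/t_0}\Big(\|X\|_\psi^2-\sup_{|t|\le t_0}\|\tau^t(X)-X\|_\psi^2\Big).$$

*Proof.* Proposition 5.1 gives $\psi(YB)=\psi(\tau^{-i\beta}(B)Y)$ for all $Y\in\mathfrak A$ and all products $B$ of operators $\rho(G)$. In particular, $\psi$ is a KMS state on $\mathfrak B$. Let $\Xi$ be the GNS vector of $\psi$, and let $\mathcal H_0=\overline{\mathfrak B\Xi}$.

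Since $\mu_1$ is bounded, $\limsup_T\|\tau^t(\mathrm n(F))-\mathrm n(F)\|_T\le C|t|$. Smoothing in space and time, we find a bounded sequence $\rho(G_m)$ such that $Z_m=\mathrm n(F)-\rho(G_m)$ satisfies $\|Z_m\|_\psi\to0$. For $B$ as above,
$$\|Z_mB\|_\psi^2=\psi\big(\tau^{-i\beta}(B)B^*Z_m^*Z_m\big)\to0 .$$
So $\mathfrak A$ leaves $\mathcal H_0$ invariant, and acts there in the von Neumann algebra generated by $\mathfrak B$.

The KMS condition extends to this algebra [6, Section 5.3]. Consequently $\psi(XX^*)=\int e^{-\beta\nu}dm_X(\nu)$, where $m_X$ is the spectral measure of $X\Xi$ for the generator of time translations. The average of $|e^{i\nu t}-1|^2$ over $|t|\le t_0$ is at least one when $|\nu|\ge2/t_0$. This proves the lemma. ∎

### 7.2 Transport at Bounded Cost

Let $\gamma$ be a polygonal path from $0$ to $a$ with edges $v_1,\dots,v_m$. Put $f_\gamma=\int_\gamma\sum_ch_{c,y}\,dy_c$ and
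$$\Theta_\gamma(x)=\int_{x+\gamma}A\cdot dy=\varphi(e^{-ik\cdot x}f_\gamma).$$
For $J\subset\{1,\dots,N\}$, we denote sums over $j\in J$ by $x_J,p_J,\pi_J$. The magnetic translation of the electrons in $J$ along $\gamma$ is
$$\mathcal U_\gamma^J=e^{-iv_m\cdot\pi_J}\cdots e^{-iv_1\cdot\pi_J}=e^{-ia\cdot p_J}\exp\Big(i\sum_{j\in J}\Theta_\gamma(x_j)\Big).$$
Conjugation by it replaces $\pi_j$, $j\in J$, by $\pi_j+C_\gamma(x_j)$, where
$$C_\gamma(x)=\nabla\Theta_\gamma(x)+A(x)-A(x+a)=\int_\gamma dy\times\mathsf B(x+y).$$
Along a straight line, the fluctuations of $C_\gamma$ would grow with $|a|$. We avoid this by a suitable choice of path.

**Lemma 7.2.** *For every $a$ there is a polygonal path $\gamma$ from $0$ to $a$ with $\|\langle k\rangle^7|k|^{-1/2}f_\gamma\|\le1$.*

*Proof.* Consider the real Hilbert space of transverse $f$ with $f(-k)=\overline{f(k)}$ and with this norm finite. The vectors $f_\gamma$ of closed polygonal loops based at $0$ form an additive subgroup.

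Go to a point $y$, run $n$ times around a square of area $t/n$ with normal $e$, and return the same way. As $n\to\infty$, dominated convergence shows that $f_\gamma$ tends to
$$\pm t\,\kappa(k)|k|^{-1/2}\,i(k\times e)\,e^{-ik\cdot y}.$$
So the closure of the subgroup contains the real span of these functions. By Fourier uniqueness, a vector $f$ orthogonal to all of them satisfies $k\times f=0$, hence vanishes. Thus the loops are dense. Precede the segment $[0,a]$ by a loop which nearly cancels its contribution. ∎

With $\chi$ as in Section 6 and $r'\ge r\geq 1$, put
$$\chi_J^{r'}=\prod_{j\in J}\chi(x_j/r)\prod_{j\notin J}\big(1-\chi(x_j/r')\big),\qquad\chi_J=\chi_J^r .$$
Then $\sum_J\chi_J=1$. We also need a cutoff on large fields. It is $e^{-\varepsilon\mathsf Q}$, with
$$\mathsf Q=\sum_{|\alpha|\le3}\int_O|\partial^\alpha C(x)|^2dx ,$$
in one of two versions:

- **(a)** $C=C_\gamma$ and $O=\{|x|\le2r\}$;
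- **(b)** $C=\mathsf B$ and $O$ is a ball containing $\gamma+\{|x|\le2r\}$.

The operator $e^{-\varepsilon\mathsf Q}$ commutes with $x$, $\pi$ and $\mathcal U_\gamma^J$. It is a Gaussian average of Weyl operators, and so it preserves $\mathcal D$.

**Lemma 7.3.** *We have $\|1-e^{-\varepsilon\mathsf Q}\|_\psi^2\le C\varepsilon$ and*
$$\limsup_T\big\|[K,\,\mathcal U_\gamma^J\chi_J^{r'}e^{-\varepsilon\mathsf Q}]\big\|_T\le C_\varepsilon .$$
*In case (a), with $r'=r$ and $\gamma$ from Lemma 7.2, the constants do not depend on $a$. In case (b) they are uniform over the initial pieces of a given path.*

*Proof.* By Proposition 6.2, the fields $\partial^\alpha C(x)$, $[L,\partial^\alpha C(x)]$ and $[L,\Theta_\gamma(x)]$ are bounded in $\limsup_T\|\cdot\|_T$. Their mutual commutators are bounded numbers. In case (a) all these bounds are uniform in $a$, by (6.3), (6.4) and Lemma 7.2. The first claim follows from $(1-e^{-\varepsilon\mathsf Q})^2\le\varepsilon\mathsf Q$.

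The operator $(\mathcal U_\gamma^J)^*K\,\mathcal U_\gamma^J-K$ is the sum of
$$\sum_{j\in J}\Big(\tfrac12\big(\pi_j\cdot C_\gamma+C_\gamma\cdot\pi_j+C_\gamma^2\big)+i[L,\Theta_\gamma]\Big)(x_j)$$
and a bounded function of $x$. By Sobolev's inequality, $|C_\gamma|^2+|\nabla C_\gamma|^2\le C\mathsf Q$ on $\{|x|\le2r\}$. Every power of $\mathsf Q$ is bounded after multiplication by $e^{-\varepsilon\mathsf Q}$. So after reordering, the only unbounded factor in each term is a single localized $\pi_j$ or a single $[L,\Theta_\gamma](x_j)$, standing on the right. Proposition 6.2 bounds these, and it also bounds $[K,\chi_J^{r'}]$. Finally,
$$[K,e^{-\varepsilon\mathsf Q}]=e^{-\varepsilon\mathsf Q}\Big(-\varepsilon[L,\mathsf Q]+\tfrac{\varepsilon^2}2[[L,\mathsf Q],\mathsf Q]\Big).$$
Here $[L,\mathsf Q]$ equals $2\sum_\alpha\int_O\partial^\alpha C\cdot[L,\partial^\alpha C]$ plus a constant. The double commutator is a quadratic form in $C$, bounded by a multiple of $\mathsf Q$. The Cauchy–Schwarz inequality completes the proof. ∎

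The function $r\mapsto\psi(\sum_j\mathbb 1_{|x_j|\le r})$ is increasing and bounded. So for every $\varepsilon_0>0$, all large $r$ satisfy
$$\psi\Big(\sum_j\mathbb 1_{r<|x_j|\le r''}\Big)\le\varepsilon_0^2\qquad\text{for all }r''>r .\tag{7.1}$$
We now realize the transport by a sequence of kicks with external potentials, which belong to $\mathfrak A$.

**Lemma 7.4.** *Assume (7.1). For every polygonal path $\gamma$ there are a unitary $X_\gamma\in\mathfrak A$ and phases $c_J$ such that*
$$\Big\|X_\gamma-\sum_Jc_J\,\mathcal U_\gamma^J\chi_J\Big\|_\psi\le C_N\varepsilon_0 .$$

*Proof.* Take $r'$ so large that $\gamma+\{|x|\le2r\}\subset\{|x|\le r'\}$. Choose real $F_l\in C_c^\infty(\{|x|<2r'\})$ equal to $v_l\cdot x$ for $|x|\le r'$. Put
$$X_l=\tau^\delta\big(e^{-i\mathrm n(F_l)/\delta}\big)\,e^{i\mathrm n(F_l)/\delta},\qquad X_\gamma=\tau^{(m-1)\delta}(X_m)\cdots\tau^\delta(X_2)\,X_1 .$$

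Fix $J$. Let $Z_l=\mathcal U^J_{\gamma_l}\chi_J^{2r'}e^{-\varepsilon\mathsf Q}$, where $\gamma_l$ consists of the first $l$ edges and $\mathsf Q$ is as in (b). On the ranges of $Z_{l-1}$ and $Z_l$ we have $\mathrm n(F_l)=v_l\cdot x_J$. Moreover,
$$e^{-i\delta K}e^{iv_l\cdot x_J/\delta}=c\,e^{iv_l\cdot x_J/\delta}\,e^{-i(\delta K+v_l\cdot\pi_J)}$$
with a constant phase $c$. Duhamel's formula gives
$$e^{-i(\delta K+v_l\cdot\pi_J)}Z_{l-1}-Z_le^{-i\delta K}=-i\delta\int_0^1e^{-i(1-s)(\delta K+v_l\cdot\pi_J)}\,[K,e^{-isv_l\cdot\pi_J}Z_{l-1}]\,e^{-is\delta K}ds .$$
The commutator is moderate on $\xi_t$, so the time shift $s\delta$ does not affect its bound in Lemma 7.3. Therefore
$$\|X_lZ_{l-1}-c\,\tau^\delta(Z_l)\|_\psi=O(\delta).$$
Iterating, and using the invariance of $\psi$ and Lemma 7.3 once more, we get $\|X_\gamma Z_0-c_JZ_m\|_\psi=O(\delta)$.

By (7.1), $\|\chi_J-\chi_J^{2r'}\|_\psi\le\varepsilon_0$. Choose $\varepsilon$ small, then $\delta$ small, and sum over $J$. ∎

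### 7.3 Putting Things Together

*Proof of Theorem 2.2.* Suppose the assertion fails for some $\xi$. Then there are a cluster point $\psi$ and $p>0$ such that $\|\chi_\emptyset\|_\psi^2\le1-p$ for all large $r$. We fix $\varepsilon_0$, small in terms of $p$ and $N$ only, and then $r$ such that (7.1) holds as well.

For $|a|>5r$ put
$$Y_a=\min\Big\{1,\ \sum_j\chi\Big(\frac{x_j-a}{2r}\Big)\Big\}\in\mathfrak A .$$
This operator detects an electron near $a$. Take $\gamma$ from Lemma 7.2 and $X_\gamma$ from Lemma 7.4, and let $X=Y_aX_\gamma$.

For $J\ne\emptyset$ we have $Y_a\,\mathcal U_\gamma^J\chi_J=\mathcal U_\gamma^J\chi_J$. By (7.1), $\|Y_a\chi_\emptyset\|_\psi\le\varepsilon_0$. Hence $X$ is within $C_N\varepsilon_0$ of $\sum_{J\ne\emptyset}c_J\,\mathcal U_\gamma^J\chi_J$, and also of $X_\gamma-c_\emptyset\chi_\emptyset$. Since $X_\gamma$ is unitary,
$$\|X\|_\psi\ge1-\sqrt{1-p}-C_N\varepsilon_0\ge p/4 .$$

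By case (a) of Lemma 7.3, we can choose $\varepsilon$ independently of $a$ such that
$$Z=\sum_{J\ne\emptyset}c_J\,\mathcal U_\gamma^J\chi_Je^{-\varepsilon\mathsf Q}$$
satisfies $\|X-Z\|_\psi\le C_N\varepsilon_0$. The same lemma gives $\|\tau^t(Z)-Z\|_\psi\le C|t|$, with $C$ independent of $a$. So there is $t_0>0$, independent of $a$, such that $\|\tau^t(X)-X\|_\psi\le p/8$ for $|t|\le t_0$. Lemma 7.1 yields
$$\psi(Y_a^2)=\psi(XX^*)\ge\tfrac3{64}\,p^2e^{-2\beta/t_0}\qquad\text{for all }|a|>5r .$$
For any finite set of points $a$ at mutual distances at least $10r$, however, $\sum_aY_a^2\le N$. This is a contradiction. The reduction in Section 2.6 now gives the theorem for all normal states. ∎

## A Construction of the Dynamics

*Proof of Proposition 2.1.* We compare $K$ with a Pauli–Fierz operator for massive photons; for the basic domain result compare [13]. Let $L_+=d\Gamma(\langle k\rangle\oplus\langle k\rangle)$ and
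$$H_\theta=1+\tfrac12\sum_j(p_j-\theta A(x_j))^2+x^2+L_+,\qquad0\le\theta\le1 .$$
Let $\mathcal H^m$ be the scale of spaces with norms $\|\cdot\|_m$.

Give weight one to $x$, $p$ and the Segal fields which arise from $A$ by repeated commutation. Give weight two to $L$ and $L_+$, and weight zero to smooth functions with bounded derivatives. A polynomial of weight $w$ maps $\mathcal H^{m+w}$ to $\mathcal H^m$, and a commutator lowers the total weight by at least one.

Since $A(x_j)^2\le C(L_++1)$, the forms of $H_\theta$ and $H_0$ are equivalent, uniformly in $\theta$. Hence, for $l\ge1$ and $\eta\in\mathcal D$,
$$\|\eta\|_{2l+1}^2\le C\langle H_0^l\eta,H_\theta H_0^l\eta\rangle\le C\|\eta\|_{2l+1}\big(\|H_\theta\eta\|_{2l-1}+\|\eta\|_{2l}\big).$$
By interpolation and $\|\eta\|\le\|H_\theta\eta\|$, this gives $\|\eta\|_{2l+1}\le C\|H_\theta\eta\|_{2l-1}$. The continuity method in $\theta$ and interpolation show that $H_1:\mathcal H^{m+2}\to\mathcal H^m$ is an isomorphism for all $m\geq-1$. Thus $H_1$ is self-adjoint on $\mathcal H^2$, and its powers define the same scale.

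Now $[K,H_1]=[V+L-x^2-L_+,H_1]$ has weight two. So for $m\ge1$,
$$\|K\eta\|\le C\|H_1^m\eta\|,\qquad\pm i[K,H_1^m]\le C_mH_1^m .$$
By the commutator theorem [21, Theorem X.37], [9], these bounds imply that $K$ is essentially self-adjoint on $\mathcal D$. They also imply that $e^{-itK}$ preserves the form domain of $H_1^m$, with at most exponential growth of the form.

Finally, $\mathfrak M'$ is generated by Weyl operators $W'$ which preserve $\mathcal D$. They and their free time translates commute with $K-L$. Differentiation on $\mathcal D$ shows that $e^{itK}e^{-itL}W'e^{itL}e^{-itK}=W'$. Hence $e^{itK}e^{-itL}\in\mathfrak M$ for all $t$. ∎
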